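\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[A projection estimate for total mean curvature]{A sharp projection estimate for total mean curvature in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact $m$-dimensional submanifold of Euclidean space, of any codimension and possibly with boundary. We prove that $\int_M |H| + \pi \, |\partial M| \geq 2\pi \, V_{m-1}(M)$, where $V_{m-1}(M)$ is the normalized mean volume of the $(m-1)$-dimensional projections of $M$. Equality holds for convex hypersurfaces and for flat convex domains. We obtain a sharp inequality of this kind for each integral $\int_M |H|^j$, $1 \leq j \leq m$. We also prove a sharp Cauchy inequality for solutions of the Plateau problem, with arbitrary singularities.
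\end{abstract}
\maketitle

\section{Introduction}

The inscribed radius estimate of Brendle \cite{Brendle1} shows that, along a mean convex flow, an upper bound for the mean curvature at one point forces the hypersurface to enclose a ball of definite size. Here we study a global relation between size and mean curvature, which needs neither a flow nor a sign condition. We ask how much mean curvature a submanifold must have in order to cast shadows of a given size.

For a compact set $X \subset \R^N$ and $0 \leq i < N$, let
\[V_i(X) = \binom{N}{i} \, \frac{\omega_N}{\omega_i \, \omega_{N-i}} \int_{G(N,i)} \mathcal{H}^i(\pi_P(X)) \, dP.\]
Here $\omega_i$ is the volume of the unit ball in $\R^i$, $\pi_P$ is the orthogonal projection to $P$, and $dP$ is the invariant probability measure. The projections are measured \emph{without multiplicity}. For convex $X$, Kubota's formula identifies $V_i(X)$ with the $i$-th intrinsic volume \cite{Schneider}. In general, $V_i(X)$ is a multiple of the measure of the set of affine $(N-i)$-planes that meet $X$. It is also a multiple, depending only on $i$, of the expected volume of the image of $X$ under a Gaussian $i \times N$ matrix. In particular, it does not change if we increase $N$.

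We write $H$ for the trace of the second fundamental form, and $H_\partial$ for the mean curvature vector of $\partial M$ as a submanifold of $\R^N$.

\begin{theorem}
\label{main}
Let $M$ be a compact immersed submanifold of $\R^N$ of dimension $m \geq 2$, possibly with boundary. Then
\begin{equation}
\label{first}
\int_M |H| + \pi \, |\partial M| \geq 2\pi \, V_{m-1}(M).
\end{equation}
More generally, for $1 \leq j \leq m$ we have
\[\frac{\binom{m}{j}}{|S^j|} \int_M \Big ( \frac{|H|}{m} \Big )^j + \frac{\binom{m-1}{j-1}}{|S^{j-1}|} \int_{\partial M} \Big ( \frac{|H_\partial|}{m-1} \Big )^{j-1} \geq V_{m-j}(M).\]
If $M$ is closed and connected and $j \geq 2$, equality holds if and only if $M$ is a round sphere.
\end{theorem}

Both coefficients are optimal for every $j$, as round spheres and flat balls show. In (\ref{first}), equality holds for every closed convex hypersurface of an $(m+1)$-plane and for every convex domain in an $m$-plane.

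For minimal submanifolds, (\ref{first}) says that $|\partial M| \geq 2 \, V_{m-1}(M)$. This remains true in the presence of singularities. Given a closed embedded submanifold $Y$, we say that a compact set $S$ \emph{spans} $Y$ if, for every $y \in Y$, the set $S$ meets all sufficiently small spheres centered at $y$ in the normal space of $Y$ at $y$. These spheres link $Y$. Hence the support of an integral current, or of a flat chain mod $2$, spans $Y$ whenever its boundary is $Y$.

\begin{theorem}
\label{plateau}
Let $m \geq 2$, and let $Y$ be a closed embedded $(m-1)$-dimensional submanifold of $\R^N$, not necessarily connected. Let $S$ be a compact set which spans $Y$ and is the support of an $m$-varifold that is stationary in $\R^N \setminus Y$. Then
\[|Y| \geq 2 \, V_{m-1}(S).\]
\end{theorem}

For a flat convex domain, this is Cauchy's surface area formula. Note that $S$ may be the union of several solutions of the Plateau problem for $Y$.

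For closed $M$, the case $j=m$ of Theorem \ref{main} is the inequality of Fenchel, Willmore, and Chen \cite{Chen} (see also \cite{Chern-Lashof}). If $M$ is connected, then $V_1(M)$ is a multiple of the mean width, so the case $j=m-1$ is a sharp mean width counterpart of Topping's diameter estimate \cite{Topping1}.

The closest earlier result is the recent mean width inequality of Topping \cite{Topping2}, which gives (\ref{first}) for closed surfaces in $\R^3$; see the account in \cite[Theorem 2.4]{Fogagnolo-Mazzieri}. It is a main ingredient in the proof by Fogagnolo and Mazzieri \cite{Fogagnolo-Mazzieri} of the Minkowski inequality for mean convex surfaces (see also \cite{Li-Li}). Topping passes to the mean convex hull, whose plane sections have no holes, and applies Crofton's formula. As pointed out in \cite{Fogagnolo-Mazzieri}, the mean convex hull gives no such information on two-dimensional sections in higher dimensions.

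We keep the idea of enlarging and then slicing, but we lower the dimension one step at a time and enlarge again at each step. This leads to the following statement about domains, which we will apply to tubes. Let $\sigma_k$ denote the $k$-th elementary symmetric function, and let $\Gamma_k = \{\sigma_1 > 0, \hdots, \sigma_k > 0\}$. We put $\sigma_k^+ = \sigma_k$ on $\Gamma_k$ and $\sigma_k^+ = 0$ elsewhere. On a hypersurface, these functions are evaluated at the principal curvatures with respect to the outward normal.

\begin{theorem}
\label{domain}
Let $1 \leq k \leq n$, let $\Omega \subset \R^{n+1}$ be a bounded open set with smooth boundary, and let $K \subset \Omega$ be compact. Then
\[\int_{\partial \Omega} \sigma_k^+ \geq |S^k| \, V_{n-k}(K).\]
\end{theorem}

The enlargement is obtained from a graph of prescribed curvature in $\R^{n+2}$. The use of an extra dimension to resolve jumps is borrowed from elliptic regularization \cite{Ilmanen}, \cite{Huisken-Ilmanen}. Curvature equations were used in connection with quermassintegrals by Trudinger \cite{Trudinger}.

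\section{Some auxiliary results}

We identify a symmetric form $B$ with its eigenvalues, and we denote its Newton tensors by $T_k$. Thus $T_0 = I$ and $T_k = \sigma_k \, I - T_{k-1} B$. For a unit vector $e$, we have $T_k(e,e) = \sigma_k(B|_{e^\perp})$. The following facts are standard \cite{CNS3}.

\begin{itemize}
\item[(i)] $\Gamma_k$ is an open convex cone, with closure $\{\sigma_1 \geq 0, \hdots, \sigma_k \geq 0\}$. Adding a nonnegative form preserves $\Gamma_k$ and does not decrease $\sigma_k$. The function $\sigma_k^+$ is continuous.
\item[(ii)] If $B \in \Gamma_{k+1}$, then the restriction of $B$ to any hyperplane lies in $\Gamma_k$. Hence $B$ has positive trace on every subspace of codimension $k$.
\item[(iii)] If $B|_{e^\perp} \in \Gamma_k$, then $B + \Lambda \, e \otimes e \in \Gamma_{k+1}$ for all large $\Lambda$.
\end{itemize}

The Newton tensors of a Euclidean Hessian, and those of the second fundamental form $A$ of a hypersurface, are divergence-free \cite{Reilly}. In this section and the next two, we fix $1 \leq k \leq n-1$. We denote points in $\R^{n+2}$ by $(x,z)$, where $x \in \R^{n+1}$.

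\begin{lemma}
\label{monotone}
Let $F$ be a smooth function on an open subset of $\R^{n+2}$ with $D^2 F \in \bar{\Gamma}_{k+2}$. Let $a<b$ be regular values such that $\{a \leq F \leq b\}$ is compact. Then
\[\int_{\{F=a\}} \sigma_k \leq \int_{\{F=b\}} \sigma_k.\]
\end{lemma}

\textbf{Proof.}
After adding a small linear function, we may assume that $F$ is a Morse function. Let $T_k$ be the Newton tensor of $D^2 F$, and let $X = |\nabla F|^{-k-1} \, T_k \nabla F$. The flux of $X$ through a regular level set is the integral of $\sigma_k$ over that level set. Using $T_k \, D^2 F = \sigma_{k+1} \, I - T_{k+1}$, we obtain
\[\operatorname{div} X = (k+1) \, |\nabla F|^{-k-3} \, T_{k+1}(\nabla F,\nabla F) \geq 0\]
away from the critical points. The flux through a sphere of radius $r$ around a critical point is $O(r^{n+1-k})$. The lemma now follows from the divergence theorem. \\

The next lemma is an analogue of Oka's lemma for pseudoconvex domains. It is important that the exponent does not depend on the domain.

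\begin{lemma}
\label{oka}
Let $D \subset \R^{n+2}$ be a bounded open set with smooth boundary, whose principal curvatures lie in $\Gamma_{k+1}$. Let $d$ be the distance to the complement of $D$. Then the convolution of $d^{-n}$ with a nonnegative mollifier supported in a ball of radius $r$ has Hessian in $\bar{\Gamma}_{k+2}$ on the set $\{d>r\}$.
\end{lemma}

\textbf{Proof.}
The function $d^{-n}$ is locally semiconvex in $D$, so the singular part of its distributional Hessian is nonnegative. The cut locus is closed and has measure zero. By (i), it suffices to show that $D^2(d^{-n}) \in \bar{\Gamma}_{k+2}$ away from the cut locus.

Let $\kappa_1,\hdots,\kappa_{n+1}$ be the principal curvatures at the nearest boundary point, and let $\lambda_i(t) = \kappa_i/(1-t\kappa_i)$ for $0 \leq t \leq d$. Since $\lambda_i(t) \geq \kappa_i$, we have $\lambda(t) \in \Gamma_{k+1}$. Up to a positive factor, the eigenvalues of $D^2(d^{-n})$ are $\lambda_1(d), \hdots, \lambda_{n+1}(d)$ and $(n+1)/d$. Therefore, we only have to check that
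\begin{equation}
\label{quotient}
\frac{\sigma_{k+2}(\lambda(d))}{\sigma_{k+1}(\lambda(d))} \geq -\frac{n+1}{d}.
\end{equation}
Let $p(t) = \prod_i (1-t\kappa_i)$. The identity $p(t+h) = p(t) \prod_i (1-h\lambda_i(t))$ gives
\[(-1)^l \, p^{(l)}(t) = l! \, p(t) \, \sigma_l(\lambda(t)).\]
The polynomial $q = (-1)^{k+1} \, p^{(k+1)}$ has only real roots $t_\alpha$, and it is positive on $[0,d]$. Consequently,
\[(k+2) \, \frac{\sigma_{k+2}(\lambda(d))}{\sigma_{k+1}(\lambda(d))} = -\frac{q'(d)}{q(d)} = \sum_\alpha \frac{1}{t_\alpha-d}.\]
There are at most $n+1$ terms. A root $t_\alpha>d$ gives a positive term, and a root $t_\alpha<0$ gives a term greater than $-1/d$. This proves (\ref{quotient}). \\

Finally, consider a hypersurface $\Sigma \subset \R^{n+2}$ with outward unit normal $\nu$. The height function $z$ satisfies $\nabla^2 z = -\nu_z \, A$ and $\nabla \nu_z = A \nabla z$. Hence
\begin{equation}
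\label{div}
\operatorname{div}(T_l \nabla z) = -(l+1) \, \sigma_{l+1} \, \nu_z.
\end{equation}
Along a regular horizontal slice of $\Sigma$, we have
\begin{equation}
\label{slice}
T_l(\nabla z,\nabla z) = |\nabla z|^{l+2} \, \sigma_l',
\end{equation}
where $\sigma_l'$ is the $l$-th curvature of the slice, viewed as a hypersurface in $\R^{n+1}$. If $\Sigma$ is closed, then (\ref{div}) implies $\int_\Sigma T_{k-1}(A\nabla z,\nabla z) = k \int_\Sigma \sigma_k \, \nu_z^2$. Since $T_k = \sigma_k \, I - T_{k-1} A$, it follows that
\begin{equation}
\label{total}
\int_\Sigma \sigma_k = \int_\Sigma T_k(\nabla z,\nabla z) + (k+1) \int_\Sigma \sigma_k \, \nu_z^2.
\end{equation}

\section{A prescribed curvature problem}

For a function $u$ on a subset of $\R^{n+1}$, let $\sigma_l[u]$ denote the $l$-th curvature of the graph, regarded as the boundary of the epigraph. We call $u$ \emph{admissible} if the principal curvatures of the graph lie in $\Gamma_{k+1}$.

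We will use the following special case of the existence theorem of Lin and Trudinger \cite[Theorem 1.1]{Lin-Trudinger}, which builds on \cite{CNS5}. Recall that $k+1 < n+1$. Let $f(x,z)$ be a smooth positive function on $\bar{B}_R \times \R$, with $\partial_z f \geq 0$ and $f(\cdot,0) \leq \sigma_{k+1}(\partial B_R)$ on $\partial B_R$. Suppose that some smooth admissible function $\underline{u}$ vanishes on $\partial B_R$ and satisfies $\sigma_{k+1}[\underline{u}] \geq f(x,\underline{u})$. Then there is an admissible $u \in C^\infty(\bar{B}_R)$ with $\sigma_{k+1}[u] = f(x,u)$ in $B_R$ and $u=0$ on $\partial B_R$.

Given positive numbers $R,L,Q$, we say that $u \in C^\infty(\bar{B}_R)$ is an \emph{$(L,Q)$-well} if $u$ is admissible, $u=0$ on $\partial B_R$, and
\[-L-R-1 \leq u \leq 0, \qquad (k+1) \int_{B_R} \sigma_{k+1}[u] \, dx \leq Q.\]

\begin{proposition}
\label{well}
Let $\Omega \subset B_{R-2} \subset \R^{n+1}$ be an open set with smooth boundary, and let $Z$ be a closed subset of $\bar{\Omega}$. Put $\Sigma_t = \{x \in \Omega: \dist(x,\partial\Omega) = t\}$, and suppose that
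\[Q > \limsup_{t \to 0} \int_{\Sigma_t \cap Z} \sigma_k^+.\]
Then the following holds for all sufficiently small $\rho>0$ and all $L>0$. Let $\Phi$ be a smooth convex function on $[0,\infty)$ with $\Phi(0)=0$ and $\Phi=-L$ on $[\rho,\infty)$, and let $\varphi = \Phi(\dist(\cdot,\partial\Omega))$ on $\bar{\Omega}$. Then there is an $(L,Q)$-well $u$ such that $u-\varphi < 1$ at every local maximum of $u-\varphi$ in $Z \cap \Omega$.
\end{proposition}

\textbf{Proof.}
Let $s(t) = |\Phi'|/\sqrt{1+\Phi'^2}$. This function is nonincreasing, takes values in $[0,1)$, and vanishes for $t \geq \rho$. Over $\Sigma_t$, the graph of $\varphi$ has principal curvatures $s\kappa_1,\hdots,s\kappa_n$ and $-s'$, where $\kappa$ denotes the principal curvatures of $\Sigma_t$. If these lie in $\Gamma_{k+1}$, then $\kappa \in \Gamma_k$ by (ii). Therefore,
\[\sigma_{k+1}^+[\varphi] \leq -s' \, s^k \, \sigma_k^+(\kappa) + C\]
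for $t \leq \rho$, where $C$ depends only on $\Omega$. Integrating gives
\[(k+1) \int_Z \sigma_{k+1}^+[\varphi] \, dx \leq \sup_{0<t\leq\rho} \int_{\Sigma_t \cap Z} \sigma_k^+ + C\rho < Q\]
if $\rho$ is small. The smallness condition does not involve $L$.

Since $Z$ is closed, there is a smooth function $g \geq 0$ with support in $B_{R-1}$ such that $g \geq \sigma_{k+1}^+[\varphi]$ on $Z$ and $(k+1) \int g < Q$. Choose $0 < \varepsilon < (R+1)^{-k-1}$ so that $(k+1) \int_{B_R} (\varepsilon+g) \leq Q$. We extend $\varphi$ to a smooth function on $\R^{n+1}$ with $\varphi \geq -L$. Let $\theta$ be a smooth nondecreasing function with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. We define
\[f(x,z) = \varepsilon + g(x) \, \theta(z-\varphi(x)).\]

For large $a$, the function $\underline{u} = a \, (|x|^2-R^2)$ is at most $-L$ on $B_{R-1}$, so $f(x,\underline{u}) = \varepsilon$. Its graph is convex, and $n$ of its principal curvatures are at least $(R+1)^{-1}$. Thus $\underline{u}$ is a subsolution, and the existence theorem gives an admissible solution $u$. The integral bound holds because $f \leq \varepsilon+g$. We have $u \leq 0$ because the graph has positive mean curvature.

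Next, let $v = -L-\sqrt{(R+1)^2-|x|^2}$. At a positive maximum of $v-u$, we would have $u<-L$, and hence $\varepsilon = \sigma_{k+1}[u] \geq \sigma_{k+1}[v] > \varepsilon$. So $u \geq v \geq -L-R-1$.

Finally, suppose that $u-\varphi$ has a local maximum at a point of $Z \cap \Omega$, with value at least $1$. At this point, $\nabla u = \nabla \varphi$ and $D^2 u \leq D^2 \varphi$. By (i),
\[g \geq \sigma_{k+1}^+[\varphi] \geq \sigma_{k+1}[u] = \varepsilon+g,\]
which is impossible. \\

\section{Passing to a cylinder}

The horizontal slices of a well have principal curvatures in $\Gamma_k$ only. However, a very deep well is close to a cylinder at most heights, and the cross-section of that cylinder has principal curvatures in $\bar{\Gamma}_{k+1}$.

\begin{proposition}
\label{cylinder}
Let $K \subset B_{R-2}$ be compact, and let $0<\rho_1 \leq 1$. Suppose that, for every large integer $L$, there is an $(L,Q)$-well $u$ with $u \leq 1-L$ on the $\rho_1$-neighborhood of $K$. Then $K$ is contained in a bounded open set $E \subset \R^{n+1}$ with smooth boundary, such that the principal curvatures of $\partial E$ lie in $\bar{\Gamma}_{k+1}$ and $\int_{\partial E} \sigma_k \leq Q$.
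\end{proposition}

\textbf{Proof.}
Throughout the proof, $C$ denotes a constant which is independent of $L$.

\emph{Step 1: A long closed hypersurface.}
By the Hopf lemma, $\nabla u \neq 0$ on $\partial B_R$. Hence we can choose $0<b<1$ so small that the level sets $\{u=t\}$, $-2b \leq t \leq 0$, are regular, and their integrals of $\sigma_k$ and $\sigma_{k-1}$ are at most $C$. We define
\[D = \big \{ (x,z) \in B_R \times \R: u(x) + \Lambda^{-1} \log \cosh(\Lambda z) < -b \big \}.\]
This is a smoothly bounded sublevel set of $e^{\Lambda(u+z)} + e^{\Lambda(u-z)}$. If $\Lambda$ is large, both summands have Hessian in $\Gamma_{k+2}$, by (iii) and compactness. By (i) and (ii), the principal curvatures of $\partial D$ lie in $\Gamma_{k+1}$. We also take $\Lambda \geq 1$ so large that $\tanh(\Lambda b)^{-k-1} \leq 1+1/L$. Note that $|z| \leq L+R+2$ on $D$.

We claim that
\begin{equation}
\label{long}
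\int_{\partial D} \sigma_k \leq 2LQ + C.
\end{equation}
Let $s = |\nabla u|/\sqrt{1+|\nabla u|^2}$. Applying (\ref{div}) and (\ref{slice}) to the graph of $u$ gives
\[\int_{\{u=t\}} s^{k+1} \, \sigma_k' = (k+1) \int_{\{u<t\}} \sigma_{k+1}[u] \, dx \leq Q\]
for every regular value $t$. The slice of $\partial D$ at height $z$ is a level set of $u$, and it satisfies $\sigma_k' \geq 0$. Along this slice,
\[|\nabla z| = \frac{|\nabla u|}{\sqrt{|\nabla u|^2+\tanh^2(\Lambda z)}} \leq \frac{s}{|\tanh(\Lambda z)|}.\]
Therefore, the integral of $|\nabla z|^{k+1} \sigma_k'$ over the slice is at most $(1+1/L) \, Q$ for almost all $|z| \geq b$. For $|z| \leq b$ it is at most $C$, by our choice of $b$. The coarea formula now gives
\[\int_{\partial D} T_k(\nabla z,\nabla z) \leq 2LQ+C.\]
Moreover, $\nu_z$ has the sign of $z$. Integrating (\ref{div}) with $l=k-1$ over the two halves of $\partial D$, we obtain
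\[\int_{\partial D} \sigma_k \, \nu_z^2 \leq \int_{\partial D} \sigma_k \, |\nu_z| = \frac{2}{k} \int_{\{u=-b\}} \sigma_{k-1}' \leq C.\]
In view of (\ref{total}), this proves (\ref{long}).

\emph{Step 2: Smoothing at a fixed scale.}
Let $d$ be the distance to the complement of $D$. The set $D$ is symmetric in $z$, and it meets each vertical line in an interval. Hence $d$ is even in $z$ and nonincreasing in $|z|$. Furthermore, $0 \leq d \leq R$, and $d \geq \rho_1$ on $K \times [3-L,L-3]$.

Put $r = \rho_1/100$, and let $W$ be the convolution of $d^{-n}$ with a radial mollifier of radius $r$. On the set $\{d>r\}$, we have
\begin{equation}
\label{squeeze}
(d+r)^{-n} \leq W \leq (d-r)^{-n}.
\end{equation}
Let $J$ be the open interval with endpoints $(20r)^{-n}$ and $(10r)^{-n}$. For $t \in J$, the set $\{W \leq t\}$ is a compact subset of $\{d \geq 9r\}$. We claim that
\begin{equation}
\label{inner}
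\int_{\{W=t\}} \sigma_k \leq \int_{\partial D} \sigma_k
\end{equation}
for every regular value $t \in J$.

To see this, let $W'$ be the mollification of $d^{-n}$ at a scale $r'<r$, and put $U = a \, (W'-(6r)^{-n})$. If $a$ is large, depending only on $r$ and $n$, then $U<W-1$ on $\{d \geq 8r\}$, and $U>W+1$ on $\{2r \leq d \leq 4r\}$. Let $\mu$ be a smooth convex function of two variables, nondecreasing in each, such that $\max \leq \mu \leq \max+1$ and $\mu = \max$ when the arguments differ by at least $1$. We define $F = \mu(W,U)$ on $\{d \geq 3r\}$ and $F = U$ on $\{r'<d \leq 3r\}$. By Lemma \ref{oka} and (i), $F$ is smooth and $D^2 F \in \bar{\Gamma}_{k+2}$.

We have $\{F \leq t\} = \{W \leq t\}$, and $F=W$ near this set. On the other hand, suppose that $\tau$ is small and $r'$ is much smaller than $\tau$. Then $\{W'=\tau^{-n}\}$ is a regular level set of $F$, and it bounds a compact sublevel set. As $r' \to 0$, it converges smoothly to $\{d=\tau\}$. We now apply Lemma \ref{monotone}, let $r' \to 0$, and then let $\tau \to 0$. This gives (\ref{inner}).

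\emph{Step 3: The limit $L \to \infty$.}
For $1 \leq i \leq L-5$, let
\begin{align*}
e_i &= \int_{\{W \in J, \ \nabla W \neq 0, \ i \leq z \leq i+1\}} \sigma_k \, |\nabla W|, \\
m_i &= \int_{B_R} \big ( d(x,i-1) - d(x,i+2) \big ) \, dx,
\end{align*}
where $\sigma_k$ refers to the level sets of $W$. Both integrands are nonnegative. By (\ref{long}), (\ref{inner}), the coarea formula, and symmetry, we have $\sum_i e_i \leq |J| \, (LQ+C)$. Clearly, $\sum_i m_i \leq C$. Hence there is an index $i$ with
\[e_i + \sqrt{L} \, m_i \leq |J| \, Q + o(1)\]
as $L \to \infty$.

We translate $z$ by $-i$ and pass to a subsequence. The functions $d$ are $1$-Lipschitz, so they converge uniformly on $\bar{B}_R \times [-1,2]$. Since $m_i \to 0$, the limit $d_\infty$ does not depend on $z$. It follows that $W$ converges smoothly on compact subsets of $\{d_\infty>r\} \times [0,1]$ to a function $W_\infty(x)$. This function satisfies (\ref{squeeze}), with $d_\infty$ in place of $d$, and its Hessian lies in $\bar{\Gamma}_{k+2}$. Fatou's lemma and the coarea formula give
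\[\int_J \bigg ( \int_{\{W_\infty = t\}} \sigma_k \bigg ) \, dt \leq |J| \, Q,\]
where the level sets are now taken in $\R^{n+1}$.

Choose a regular value $t \in J$ for which the inner integral is at most $Q$, and let $E = \{W_\infty<t\}$. By (ii), the principal curvatures of $\partial E$ lie in $\bar{\Gamma}_{k+1}$. Since $d_\infty \geq 100r$ on $K$, we have $K \subset E$. \\

\section{Proof of Theorem \ref{domain}}

We fix $k$ and argue by induction on $n \geq k$. If $n=k$, then the Gauss map sends the points where $A \geq 0$ onto $S^n$. Therefore, $\int_{\partial \Omega} \sigma_n^+ \geq |S^n|$, which is the desired inequality.

Now suppose that $n>k$ and that the theorem holds in $\R^n$. We first establish the following statement:

\medskip
\noindent $(*)$ \emph{If $K$ and $Q$ satisfy the assumptions of Proposition \ref{cylinder}, then $Q \geq |S^k| \, V_{n-k}(K)$.}
\medskip

Let $E$ be the set constructed in Proposition \ref{cylinder}. We normalize the invariant measure on affine hyperplanes $P$ so that
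\[V_{n-k}(X) = \int V_{n-k-1}(X \cap P) \, dP\]
for all compact sets $X$. This is possible because both sides are multiples of the measure of the set of $(k+1)$-planes meeting $X$. Crofton's formula for curvature integrals \cite{Federer} gives
\[\int_{\partial E} \sigma_k = \int \bigg ( \int_{\partial E \cap P} \sigma_k \bigg ) \, dP.\]
The constant in this formula is $1$, as one sees by taking $E$ to be a ball.

Almost every $P$ is transverse to $\partial E$. For such $P$, the second fundamental form of $\partial E \cap P$ in $P$ is a positive multiple of the restriction of that of $\partial E$. It therefore lies in $\bar{\Gamma}_k$, so $\sigma_k = \sigma_k^+$ on the slice. Applying the induction hypothesis to $K \cap P \subset E \cap P$, we obtain
\[Q \geq \int_{\partial E} \sigma_k \geq |S^k| \int V_{n-k-1}(K \cap P) \, dP = |S^k| \, V_{n-k}(K).\]
This proves $(*)$.

Let $Q > \int_{\partial\Omega} \sigma_k^+$. We apply Proposition \ref{well} with $Z = \bar{\Omega}$ and with $\rho < \min\{1,\frac{1}{2} \dist(K,\partial\Omega)\}$. On $\partial\Omega$ we have $u-\varphi \leq 0$. Hence $u-\varphi<1$ throughout $\Omega$. In particular, $u \leq 1-L$ on the $\rho$-neighborhood of $K$. As $L$ is arbitrary, $(*)$ applies, and the induction is complete. Note that this also proves $(*)$ for all $n>k$.

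\section{Proof of Theorem \ref{main}}

After increasing $N$, we may assume that the codimension $c = N-m$ is at least $2$. For a unit normal vector $\nu$, let $A_\nu = -\langle \mathrm{II},\nu \rangle$. We define $A_\nu^\partial$ in the same way for $\partial M$. At a boundary point, let $S_+^c$ be the set of unit normals to $\partial M$ whose inner product with the outward conormal is nonnegative. We set $\sigma_0^+=1$.

\begin{proposition}
\label{tube}
For $1 \leq j \leq m$, we have
\[|S^{c+j-1}| \, V_{m-j}(M) \leq \int_M \int_{S^{c-1}} \sigma_j^+(A_\nu) \, d\nu + \int_{\partial M} \int_{S_+^c} \sigma_{j-1}^+(A_\nu^\partial) \, d\nu.\]
\end{proposition}

\textbf{Proof.}
Assume first that $M$ is embedded, and let $\Omega$ be its $\varepsilon$-neighborhood, where $\varepsilon$ is small. The boundary of $\Omega$ is of class $C^{1,1}$, and it is smooth outside a closed set of measure zero. By mollifying the distance function, we can approximate $\Omega$ by smooth domains whose curvatures are uniformly bounded and converge away from that set. Hence Theorem \ref{domain} holds for $\Omega$. We apply it with $K=M$, $n=N-1$, and $k=c+j-1$, so that $n-k=m-j$.

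Over an interior point of $M$, the principal curvatures of $\partial\Omega$ are $1/\varepsilon$, with multiplicity $c-1$, together with the eigenvalues of $A_\nu \, (I+\varepsilon A_\nu)^{-1}$. If the full list lies in $\Gamma_k$, then these $m$ eigenvalues lie in $\Gamma_j$, by (ii). Therefore,
\[\varepsilon^{c-1} \, \sigma_k^+ \leq \sigma_j^+(A_\nu) + o(1)\]
uniformly as $\varepsilon \to 0$. The area element is $\varepsilon^{c-1} \, (1+O(\varepsilon))$ times that of the unit normal bundle. Over $\partial M$, the curvature $1/\varepsilon$ has multiplicity $c$, and the same computation gives $\sigma_{j-1}^+(A_\nu^\partial)$. Letting $\varepsilon \to 0$ proves the proposition for embedded $M$.

If $F: M \to \R^N$ is an immersion, we choose an embedding $F'$ of $M$ into some Euclidean space and consider $F_\delta = (F,\delta F')$. From now on, $N$ denotes the larger ambient dimension. The right hand side is continuous as $\delta \to 0$. Given an $(m-j)$-plane $P$ with $j<m$, almost every point of $\pi_P(F_0(M))$ is a regular value both of $\pi_P \circ F_0$ and of its restriction to $\partial M$. Such a point lies in $\pi_P(F_\delta(M))$ for all small $\delta$. By Fatou's lemma, $V_{m-j}(F_0(M)) \leq \liminf_{\delta \to 0} V_{m-j}(F_\delta(M))$. For $j=m$ this is trivial. \\

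We now finish the proof of Theorem \ref{main}. By Maclaurin's inequality on $\Gamma_j$,
\begin{equation}
\label{maclaurin}
\sigma_j^+(A_\nu) \leq \binom{m}{j} \, \Big ( \frac{\langle -H,\nu \rangle_+}{m} \Big )^j.
\end{equation}
Integrating $(x_1)_+^j \, e^{-|x|^2/2}$ over $\R^c$ in two ways gives
\[\int_{S^{c-1}} (\nu_1)_+^j \, d\nu = \frac{|S^{c+j-1}|}{|S^j|}.\]
This produces the interior term in Theorem \ref{main}. For $j \geq 2$, the boundary term is estimated in the same way, after enlarging $S_+^c$ to $S^c$. For $j=1$, the boundary term equals $\frac{1}{2} \, |S^c| \, |\partial M|$. Dividing by $|S^{c+j-1}|$ yields the asserted inequality, and (\ref{first}) is the case $j=1$.

For a smooth convex body $X \subset \R^{l+1}$, Steiner's formula gives $\int_{\partial X} \sigma_j = |S^j| \, V_{l-j}(X)$ for $0 \leq j \leq l$. Moreover, $X$ and $\partial X$ have the same projections of dimension at most $l$. Hence equality holds in all the examples listed in the introduction.

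Finally, suppose that $M$ is closed and connected, $j \geq 2$, and equality holds. Then equality holds everywhere in (\ref{maclaurin}). So $A_\nu$ is a multiple of the identity whenever $\langle -H,\nu \rangle>0$. By linearity in $\nu$, $M$ is totally umbilic on the nonempty open set $\{H \neq 0\}$. On this set $|H|$ is locally constant, so the set is also closed. Consequently, $M$ is a round sphere.

\section{Proof of Theorem \ref{plateau}}

We may assume that $N>m$. Let $n=N-1$ and $k=N-m$, so that $1 \leq k \leq n-1$. Let $\Omega$ be the $\varepsilon$-neighborhood of $Y$, where $\varepsilon<1$ is small. We choose $R$ so that the $\varepsilon$-neighborhood of $S$ lies in $B_{R-2}$. Since $S$ spans $Y$, we have $Y \subset S$. We define
\[Z = \{x \in \bar{\Omega}: \dist(x,S) = \dist(x,Y)\}.\]

Fix $y \in Y$. There are points $y+t_i\eta_i \in S$, where $t_i \to 0$ and the $\eta_i$ are unit normals to $Y$ at $y$. We may assume that $\eta_i \to \eta$. If $y+t\nu \in Z$ for some unit normal $\nu$ and some $0<t \leq \varepsilon$, then $|t\nu-t_i\eta_i| \geq t$ for all $i$. This implies $\langle \nu,\eta \rangle \leq 0$. Thus $Z$ contains at most half of each normal sphere. These spheres have dimension $k$, so
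\[\limsup_{t \to 0} \int_{\Sigma_t \cap Z} \sigma_k^+ \leq \tfrac{1}{2} \, |S^k| \, |Y| \, (1+C\varepsilon),\]
where $C$ depends only on $Y$. Let $Q$ be any number larger than the right hand side. We apply Proposition \ref{well} with $\rho<\varepsilon/2$, and obtain an $(L,Q)$-well $u$.

On the closed $\varepsilon$-neighborhood of $S$, we define
\[\psi = \Phi(\varepsilon-\dist(\cdot,S)).\]
This is a nondecreasing function of $\dist(\cdot,S)$. Hence $\psi \leq \varphi$ on $\Omega$, with equality on $Z$. We claim that $u-\psi<1$.

If not, then $u-\psi$ attains a maximum of at least $1$ at some point $x$. Since $u \leq 0$, we have $\dist(x,S)<\varepsilon$. Let $y \in S$ be a point nearest to $x$. For $y' \in S$, we have $\dist(y'+x-y,S) \leq |x-y|$, and consequently $u(y'+x-y) \leq u(x)$. In other words, the restriction of $v = u(\cdot+x-y)$ to $S$ has a maximum at $y$.

For large $\Lambda$, the Hessian of $e^{\Lambda v}$ at $y$ lies in $\Gamma_{k+1}$. Indeed, if $\nabla v(y)=0$, this holds because $u$ is admissible. Otherwise, the level set of $v$ has principal curvatures in $\Gamma_k$, and we use (iii). By (ii), this Hessian has positive trace on every $m$-plane. The maximum principle for stationary varifolds \cite{White} states that such a function cannot have a local maximum on the support at a point near which the varifold is stationary. Therefore, $y \in Y$.

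It follows that $x \in Z \cap \Omega$. Hence $u-\varphi$ has a local maximum at $x$, with value at least $1$. This contradicts Proposition \ref{well}, and the claim is proved.

In particular, $u \leq 1-L$ on the $\frac{\varepsilon}{2}$-neighborhood of $S$. Since $L$ is arbitrary, $(*)$ gives $Q \geq |S^k| \, V_{m-1}(S)$. Letting $Q$ decrease to its lower bound, and then letting $\varepsilon \to 0$, we conclude that $|Y| \geq 2 \, V_{m-1}(S)$.

\section{Concluding remarks}

1. Let $M$ be closed, and let $f$ be a smooth nonnegative function on $M$. Applying (\ref{first}) to the superlevel sets of $f$ and using the coarea formula, we obtain
\[\int_M \big ( f \, |H| + \pi \, |\nabla f| \big ) \geq 2\pi \int_0^\infty V_{m-1}(\{f \geq t\}) \, dt.\]
Unlike the Sobolev inequality in \cite{Brendle2}, this inequality is sharp for spheres as well as for flat disks.

2. If the boundaries $\partial\Omega_t \subset \R^{n+1}$, $n \geq 2$, form a smooth mean convex solution of the mean curvature flow, then (\ref{first}) gives $-\frac{d}{dt} \, |\Omega_t| \geq 2\pi \, V_{n-1}(\bar{\Omega}_t)$. For convex solutions, this is an identity.

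3. Our results do not settle the Minkowski inequality between total mean curvature and \emph{area} for mean convex hypersurfaces of dimension $n \geq 3$, which is posed as an open problem in \cite{Fogagnolo-Mazzieri}. The enlargement in Proposition \ref{cylinder} can only increase projections, but it may swallow a part of the area, and we have no sharp estimate for that loss.

\end{document}
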